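\documentclass{article}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}

\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\renewcommand{\O}{\mathcal O}
\renewcommand{\P}{\mathbb P}
\newcommand{\wt}{\widetilde}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\HT}{\operatorname{HT}}

\begin{document}
\title{pro-\'etale uniformisation of curves away from a disc}
\author{Claude}
\date{Autonomous unpublished manuscript}
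\maketitle

\begin{abstract}
Let $C$ be a smooth projective curve of genus at least $2$ over $\C_p$ and let $\wt C$ be its perfectoid universal cover. We show that the part of $\wt C$ above a non-empty affinoid, for example above the complement of one arbitrarily small disc, depends neither on the curve nor on the affinoid. It is the product of a Cantor set with the universal cover of the closed unit disc.

The reason is that finite \'etale covers of $C$ are subject to no local constraints: all completed residue fields of $\wt C$ are algebraically closed, and every \'etale map from an affinoid to $C$ extends to a finite \'etale cover. As an application, for every $n$, any curve of genus at least $2$ is dominated modulo $p^n$ by a finite \'etale cover of $C$.
\end{abstract}

\section{Introduction}

All compact Riemann surfaces of genus $g\geq 2$ have the same universal cover, the unit disc. Over $K=\C_p$, Mumford's uniformisation is a partial substitute. It applies only to totally degenerate curves, and its covering space varies with the curve.

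There is another candidate that exists for every connected smooth projective curve $C$ of genus $g\geq 2$ over $K$, namely the limit
\[ \pi:\wt C=\varprojlim_{C'\to C}C'\longrightarrow C \]
of its pointed connected finite \'etale covers. This is a perfectoid space \cite[Corollary~5.7]{Arizona}, and $C=\wt C/\pi_1(C)$ as diamonds. Heuer proved that the analogous cover of an abelian variety is locally constant in moduli. He and Hansen conjectured the same for curves \cite[Conjecture~1.8]{Heuer}. Following a question of Litt, he also raised the possibility that $\wt C$ is one and the same space for all curves of genus $g\geq 2$ over $\C_p$ \cite[\S1.2, \S6]{Heuer}.

We prove that this last and strongest expectation holds as soon as a single disc, however small, is removed from $C$. We also identify the uniformising space. Let $\B$ be the closed unit disc over $K$ and $\wt\B$ its universal pro-finite-\'etale cover. Let $S$ be the Cantor set and put
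\[ \HH:=\wt\B\times\underline S. \]

\begin{Theorem}\label{t:unif}
Let $C$ be a connected smooth projective curve of genus $\geq 2$ over $K=\C_p$, and let $U\subseteq C$ be any non-empty affinoid open. Then there is an isomorphism of perfectoid spaces over $K$
\[ \pi^{-1}(U)\cong\HH. \]
\end{Theorem}

There is no assumption on $p$, on the reduction of $C$, or on its field of definition. Thus every $\wt C$ is a union of two copies of $\HH$, and all dependence on $C$ lies in the gluing. The statement is sharp: a short argument shows that the gluing does depend on $C$ (Proposition~\ref{p:sharp}).

\subsection{Covers with prescribed local behaviour}

An affinoid curve has a very large supply of wild covers. Already $H^1_{\text{\'et}}(\B,\F_p)$ is infinite, whereas $\pi_1(C)$ is topologically finitely generated. Our Main Theorem, from which Theorem~\ref{t:unif} is deduced, says that the covers of $C$ nevertheless account for all of them.

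\begin{Theorem}\label{t:main}
Let $C$ be a connected smooth projective curve of genus $\geq2$ over $\C_p$.
\begin{enumerate}
\item For every Berkovich point $x$ of $C$, the absolute Galois group of $\cH(x)$ injects into $\pi_1(C)$. Equivalently, all completed residue fields of $\wt C$ are algebraically closed.
\item For every connected affinoid open $U\subseteq C$, the map $\pi_1(U)\to\pi_1(C)$ is injective.
\item Every \'etale morphism $V\to C$ from a quasi-compact separated rigid space factors as an open immersion $V\hookrightarrow X$ followed by a finite \'etale morphism $X\to C$.
\end{enumerate}
\end{Theorem}

All three statements fail in genus $\leq 1$, where $\pi_1(C)$ is abelian. Part 1 is a geometric counterpart of the theorem of Chenevier--Clozel \cite{CC} on local Galois groups inside Galois groups with restricted ramification. Part 3 is a $p$-adic counterpart of Scott's theorem \cite{Scott} on lifting immersions to embeddings in finite covers of surfaces. Unlike in topology, no incompressibility hypothesis is needed. This has a consequence with no analogue for Riemann surfaces:

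\begin{Corollary}\label{c:embed}
Let $C$ be as above and let $C'$ be any connected smooth projective curve over $\C_p$. There is a finite set $R\subseteq C'(K)$ such that every quasi-compact open of $C'\setminus R$ is isomorphic to an open subspace of a connected finite \'etale cover of $C$.
\end{Corollary}

\subsection{Unramified correspondences modulo \texorpdfstring{$p^n$}{p\^{}n}}

Bogomolov and Tschinkel \cite{BT} asked whether, given two curves of genus $\geq2$ over $\overline\Q$, some finite \'etale cover of the first maps onto the second. The $p$-adic Ehrenpreis question \cite[Question~6.3]{Heuer} asks for covers of two given curves whose stable models are isomorphic modulo $p^n$. We obtain the former statement to arbitrary $p$-adic precision, which is also a one-sided form of the latter.

\begin{Theorem}\label{t:modpn}
Let $C$ and $C'$ be connected smooth projective curves of genus $\geq 2$ over $\C_p$, and let $n\geq 1$. There is a connected finite \'etale cover $X\to C$ such that the stable models of $X$ and $C'$ admit a surjective morphism over $\O_K/p^n$
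\[ \mathcal X\otimes\O_K/p^n\longrightarrow \mathcal C'\otimes\O_K/p^n. \]
\end{Theorem}

\subsection{Relation to resolution of non-singularities}

The closest earlier results concern \emph{resolution of non-singularities}, the assertion that the stable reductions of covers of $C$ acquire components above any prescribed place. This was initiated by Tamagawa \cite{Tamagawa}. Over $\overline\Q_p$ it was proved by Lepage for Mumford curves \cite{Lepage1} and by Mochizuki--Tsujimura for all hyperbolic curves \cite{MT}. The recent preprint \cite{OpenAI}, a step towards the $p$-adic section conjecture, deduces from \cite{MT} the existence of covers that have a trivial sheet outside given discs and degrees divisible by $p$ above them.

These results control where a cover is non-trivial. Theorem~\ref{t:main} prescribes the local extension itself, including wild, residually inseparable and immediate ones. We do not use the results just quoted, but we borrow several ideas from them:
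\begin{itemize}
\item That zeros of Hodge--Tate differentials produce components of positive genus is due to Lepage, as is the use of forms $\sum n_i\,dt/(t-a_i)$ to place such zeros; see \cite[\S2.2--2.3]{Lepage1} and \cite[\S1]{Lepage2}. The latter device goes back to Belyi.
\item Lemma~\ref{l:ell}, and the quotient by the stabiliser of a component in Lemma~\ref{l:annulus}, are close to constructions in \cite{MT} and \cite[\S2--4]{OpenAI}.
\end{itemize}

\subsection{Overview of the proof}

By Krasner's lemma, every finite extension of $\cH(x)$ comes from a \emph{ramified} cover of $C$. The task is therefore to remove ramification without changing anything at $x$.

Let $\Sigma\subseteq C(K)$ be the set of points near which covers of $C$ have components of positive genus. In \S\ref{s:ram} we show that ramification at $a\in\Sigma$ can be removed. An arbitrarily long annulus around $a$ lifts isomorphically to a non-separating annulus in some cover. The Jacobian of that cover then provides a $\mu_N$-torsor which, in the middle of the annulus, extracts an $N$-th root of the coordinate. The length of the annulus is what makes this work when $p\mid N$. After this base change, a cover ramified at $a$ splits along a circle around $a$, so we can replace its interior by a split cover.

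In \S\ref{s:crit} we show that $\Sigma=C(K)$. The ratio $t$ of two Hodge--Tate differentials satisfies $t^{-1}(\P^1(\Q_p))\subseteq\Sigma$. By \S\ref{s:ram} we may then use Kummer towers ramified in these fibres, and their critical points fill out a dense subset of $C(K)$. The theorems are deduced in \S\ref{s:main}.

\subsection*{Notation}

Throughout, $K=\C_p$. A \emph{curve} is a connected smooth projective curve over $K$, identified with its analytification, and $C$ is a fixed curve of genus $\geq2$. \'Etale morphisms and open immersions are meant in the rigid sense. A \emph{domain} is a quasi-compact open subspace. Points and topological notions refer to the Berkovich space, in which domains are compact. The \emph{genus} of a point of type 2 is that of its residue curve.

A \emph{cover} is a finite \'etale morphism. Covers of curves are algebraic by GAGA, and Galois covers are understood to be connected. A \emph{disc around} $a\in C(K)$ is a domain $D$ with an isomorphism $s:D\to\B$ such that $s(a)=0$, which extends to an isomorphism onto a slightly larger disc.

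\section{Preparations: covers of analytic curves}

\subsection{Recollections on skeleta}

We use the semi-stable reduction theorem in the following form; see \cite{BL} and \cite[\S3--4]{BPR}. A semi-stable model of a curve $X$ determines a finite graph $\Gamma\subseteq X$, its skeleton, and a retraction $\tau:X\to\Gamma$. Such models correspond to the finite sets of points of type 2 whose complement is a disjoint union of open discs and finitely many open annuli. The genus of $X$ is $b_1(\Gamma)$ plus the sum of the genera of the vertices.

Given finitely many domains and points of type 2, we can choose the model so that its components are smooth, the given points are vertices, and each given domain is of the form $\tau^{-1}(\Gamma_0)$ for a closed subgraph $\Gamma_0$. We then call the model \emph{adapted} to these data.

\begin{Lemma}\label{l:ell}
Let $X$ be a curve, $V\subseteq X$ a domain, $x\notin V$ a point of positive genus, and $\ell\neq p$ a prime. There is a $\Z/\ell$-cover of $X$ that splits over $V$ and has a single point above $x$.
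\end{Lemma}
\begin{proof}
Take a model adapted to $V$ and $x$. The component $Z$ corresponding to $x$ has a connected \'etale $\Z/\ell$-cover. Glue it to the trivial torsor on the union of the other components, and lift the result to the formal model. Since $V$ is the tube of an open subscheme disjoint from $Z$, the generic fibre splits over $V$.
\end{proof}

The next lemma is Stallings' completion of an immersion of graphs to a covering \cite{Stallings}.

\begin{Lemma}\label{l:stallings}
Let $X$ be a curve and $V\to X$ a morphism from a separated rigid space. Suppose that $V$ has a finite admissible covering by quasi-compact opens that map to $X$ by open immersions. Then $V$ is isomorphic over $X$ to an open subspace of a cover of $X$.
\end{Lemma}
\begin{proof}
Take a model adapted to the images of these opens. For a vertex or closed edge $\sigma$ of $\Gamma$, let $F(\sigma)$ be the finite set of sections of $V\to X$ over the connected domain $X_\sigma=\tau^{-1}(\sigma)$. The images of these sections cover $V$. Since $V\to X$ is \'etale and separated, two sections over a connected domain are equal or disjoint. Hence the restriction maps $F(e)\to F(v)$, for $v$ an endpoint of $e$, are injective, and $V$ is obtained by gluing the spaces $X_\sigma\times F(\sigma)$ along them.

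Enlarge all $F(v)$ to sets of the same cardinality $d$. Then enlarge each $F(e)$ to a set of cardinality $d$, and extend its two restriction maps to bijections. Gluing with the enlarged sets gives a cover of degree $d$ containing $V$.
\end{proof}

\subsection{Dominated covers}

\begin{Definition}
Let $U\subseteq C$ be a domain and $Y\to U$ a finite morphism, \'etale over $x\in U$. We call $Y$ \emph{dominated at $x$} if there is a Galois cover $C'\to C$ such that the fibre of $Y$ at $x$ splits over $\cH(x')$ for one, or equivalently every, $x'\in C'$ above $x$. We call a cover $Y\to U$ \emph{virtually split} if $Y\times_CC'\to U\times_CC'$ is split for some Galois cover $C'\to C$.
\end{Definition}

\begin{Lemma}\label{l:local-global}
A cover $Y\to U$ of a domain $U\subseteq C$ that is dominated at every point is virtually split.
\end{Lemma}
\begin{proof}
A cover that splits over the completed residue field of a point splits in a neighbourhood of that point \cite[Theorem~3.4.1]{Berkovich}. By compactness of $U$, there is thus a single Galois cover $C'\to C$ such that $Y'=Y\times_CC'$ is locally split over $U\times_CC'$. By Lemma~\ref{l:stallings}, $Y'$ is open in a cover $X'\to C'$. Choose a Galois cover $C''\to C$ that factors through $C'$ and splits $X'$. Then $Y\times_CC''$ is open in a split cover of $U\times_CC''$. Being finite over $U\times_CC''$, it is also closed, so it is split.
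\end{proof}

\begin{Definition}
A point of $C$ is \emph{resolved} if it is the image of a point of positive genus on a cover of $C$. We let $\Sigma\subseteq C(K)$ be the set of $a$ such that every disc around $a$ contains a resolved point.
\end{Definition}

The set $\Sigma$ is closed in $C(K)$. By L\"uroth's theorem, any point lying above a point of positive genus again has positive genus. In particular, finitely many resolved points are resolved by a single Galois cover.

\section{Removing ramification}\label{s:ram}

In this section we assume that $\Sigma$ has at least two elements. This will be verified, independently of the present section, in Proposition~\ref{p:pencil}.

\subsection{Non-separating annuli}

\begin{Lemma}\label{l:annulus}
Let $a\in\Sigma$ and let $(D,s)$ be a disc around $a$ that does not contain all of $\Sigma$. Let $A=\{r\leq|s|\leq1\}$ for some $r<1$ in $|K^\times|$. Then there are a connected cover $X\to C$ and a section $A\hookrightarrow X$ such that the skeleton of $A$ is part of a loop in $X$.
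\end{Lemma}
\begin{proof}
Choose a Galois cover $X_0\to C$ with a point of positive genus above $\{|s|<r\}$ and another above $C\setminus D$. Let $A_0\subseteq X_0$ be the preimage of $A$, and choose a prime $\ell\nmid p\deg(X_0/C)$. Lemma~\ref{l:ell}, applied to $A_0$ and each of the two points, gives two $\Z/\ell$-covers of $X_0$. Let $X_1\to C$ be the Galois closure of their compositum, with group $G$. As $A_0$ is stable under the Galois group of $X_0/C$, the cover $X_1\to X_0$ still splits over $A_0$.

Let $H\subseteq G$ be the stabiliser of a connected component above $A$. Its order is the degree of that component over $A$. This divides $\deg(X_0/C)$, so $\ell\nmid |H|$. We set $X=X_1/H$. The image in $X$ of the chosen component maps isomorphically to $A$, which gives the section.

Let $z$ be a point of type 3 on the skeleton of $A$, and $z_0\in X$ its image under the section. Then $C\setminus\{z\}$ has two connected components $C^-$ and $C^+$. Each contains a point over which $X_1\to C$ has local degree divisible by $\ell$. Since $G$ is transitive on the components of $X_1$ above $C^\pm$, the stabiliser $G'$ of any such component has order divisible by $\ell$. Its image in $X$ has degree $[G':G'\cap H]$ over $C^\pm$. Therefore:
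\begin{equation}\label{eq:degree}
\text{every component of $X$ above $C^-$ or $C^+$ has degree divisible by $\ell$.}
\end{equation}

Form the connected bipartite graph whose vertices are these components and whose edges are the points of $X$ above $z$. Each such point has exactly two directions, one above $C^-$ and one above $C^+$. The degree of a component over $C^\pm$ is the sum of the local degrees at the adjacent edges.

Suppose that the edge $z_0$ disconnects this graph. Sum the degrees of the components on one side of it, with sign $\pm$ for those above $C^\pm$. All edges other than $z_0$ cancel, so the sum is $\pm1$. This contradicts \eqref{eq:degree}. Thus $X\setminus\{z_0\}$ is connected, so $z_0$ lies on a loop. Such a loop traverses the whole skeleton of $A$.
\end{proof}

\subsection{Kummer covers of circles}

\begin{Proposition}\label{p:kummer}
Let $a\in\Sigma$, let $(D,s)$ be a disc around $a$, and let $N\geq2$ be any integer. There is $\rho<1$ in $|K^\times|$ such that the cover of the circle $\{|s|=\rho\}$ obtained by adjoining $s^{1/N}$ is virtually split.
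\end{Proposition}
\begin{proof}
Shrink $D$ and rescale $s$ so that Lemma~\ref{l:annulus} applies, and use it with $r<|pN|^4$. Choose a skeleton $\Gamma$ of $X$ in which the skeleton of $A$ is a single edge, and an oriented loop $\gamma\subseteq\Gamma$ containing this edge.

Define a continuous function $\Phi$ on $\Gamma$ as follows. It vanishes at all vertices and outside $\gamma$. Along each edge of $\gamma$, it has slope $1$ for the first $(N-1)/N$ of the length and slope $1-N$ for the remainder. Subdivide $\Gamma$ at the break points and let $\mathcal X$ be the corresponding semi-stable model. At each vertex, the sum of the outgoing slopes of $\Phi$ is $0$ or $\pm N$.

The function $\Phi$ defines a line bundle $\mathcal L$ on $\mathcal X$ with generic fibre $\O_X$, whose local generators $u$ satisfy $-\log|u|=\Phi\circ\tau$. Explicitly, $u$ is a constant near a smooth point and a constant times a power of a coordinate near a node. The degree of $\mathcal L$ on a component is, up to sign, the sum of the outgoing slopes at the corresponding vertex. So all these degrees are divisible by $N$.

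The multidegree map on $\Pic(\mathcal X)$ is surjective, as one sees from sections through smooth points. Its kernel is the group of $\O_K$-points of the semi-abelian scheme $\Pic^0_{\mathcal X/\O_K}$ \cite[\S9.4]{BLR}. This group is divisible, because $[N]$ is flat, quasi-finite and surjective, and $\O_K$ is henselian with algebraically closed fraction field. Hence $\mathcal L\cong\mathcal M^{\otimes N}$ for some $\mathcal M$. The isomorphism $\mathcal M_K^{\otimes N}\cong\O_X$ defines a $\mu_N$-torsor $X'\to X$. Over the tube of a node, it is obtained by adjoining an $N$-th root of a local generator $u$ of $\mathcal L$.

Apply this to the open annulus $\{\rho_1<|s|<\rho_2\}\subseteq A$ on which $\Phi$ has slope $1$. It takes up at least half of the length of $A$, so $\rho_1/\rho_2\leq r^{1/2}$. There the unit $u$ has the form
\[ u=c\,s^{\pm1}(1+h),\qquad c\in K^\times,\quad h=\textstyle\sum_{i\neq0}h_is^i, \]
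with $|h_is^i|<1$ on the whole annulus. On the circle of radius $\rho=(\rho_1\rho_2)^{1/2}$ this gives
\[ |h|\leq(\rho_1/\rho_2)^{1/2}\leq r^{1/4}<|pN|. \]
So $1+h$ is an $N$-th power on this circle, by the binomial series. The cover $s^{1/N}$ of the circle is therefore an open and closed part of its preimage in $X'$. It is split by a Galois cover of $C$ that splits $X'\to C$.
\end{proof}

\subsection{Patching}

\begin{Proposition}\label{p:patch}
Let $Y\to C$ be a finite morphism of curves whose branch points lie in $\Sigma$. Then $Y$ is dominated at every point $x$ that is not a branch point.
\end{Proposition}
\begin{proof}
Let $d$ be the degree and let $N\geq 2$ be divisible by all ramification indices. Choose disjoint discs $(D_i,s_i)$ around the branch points, not containing $x$. Take them so small that $Y$ is, over each $D_i$, a disjoint union of the ramified covers $s_i^{1/e}$ for various $e\mid N$. Let $\rho_i$ be given by Proposition~\ref{p:kummer}. The domains
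\[ U_{\rm in}=\textstyle\bigcup_i\{|s_i|\leq\rho_i\},\qquad U_{\rm out}=C\setminus\bigcup_i\{|s_i|<\rho_i\} \]
form an admissible covering of $C$, and they intersect in the union of the circles $\{|s_i|=\rho_i\}$.

By the choice of the $\rho_i$, there is a Galois cover $C'\to C$ such that $Y\times_CC'\to C'$ splits above $U_{\rm in}\cap U_{\rm out}$. Glue its restriction above $U_{\rm out}$ to the split cover of degree $d$ of $U_{\rm in}\times_CC'$. The result is a finite \emph{\'etale} morphism $X\to C'$, and $X$ agrees with $Y\times_CC'$ above $x$. Any Galois cover of $C$ that splits $X\to C$ thus splits the fibre of $Y$ at $x$.
\end{proof}

\section{Critical points of Kummer towers}\label{s:crit}

\subsection{Covers of discs of \texorpdfstring{$p$}{p}-power degree}

For a cover $Y\to\B$ and $c\in\B(K)$, let $\rho_Y(c)$ be the supremum of all $r\leq 1$ such that $Y$ splits over $\{|s-c|<r\}$. We detect points of positive genus through the variation of this function. This replaces the Artin--Schreier computation in \cite[\S2.2]{Lepage1} and works for all $p$ and all orders of vanishing.

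\begin{Lemma}\label{l:radius}
Let $Y\to\B$ be a torsor under a finite $p$-group. If $Y$ has no point of positive genus, then $\rho_Y(c)$ is the same for all $c$ with $|c|<1$.
\end{Lemma}
\begin{proof}
Let $E\subseteq\B$ be an open disc with radius in $|K^\times|$, and let $W$ be a connected component of its preimage. Then $W\to E$ is Galois under a $p$-group $G$. By semi-stable reduction, the preimage in $W$ of a sufficiently thin annulus at the boundary of $E$ is a disjoint union of annuli, which we call the ends of $W$. They are permuted transitively by $G$.

We claim that there is only one end. Otherwise the stabiliser of an end lies in a normal subgroup of index $p$. The quotient of $W$ by this subgroup is a connected cover of $E$ of degree $p$ that splits near the boundary. It extends to a connected cover of $\P^1$ of degree $p$, which is impossible.

Now take $E=\{|s|<1\}$. Then $W$ contains no loop. Indeed, let $w$ be a point of a loop whose image $x$ has minimal radius. Both directions of the loop at $w$ map to the direction at $x$ that points to $\infty$. Above an open disc slightly larger than the closed disc defined by $x$, they lead to two different ends of one component, contrary to the claim.

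Since $W$ has one end, no loop and no point of positive genus, gluing a disc to its end gives a curve of genus $0$. Hence $W$ is itself an open disc $\{|T|<1\}$. Write $\varphi:W\to E$ for the covering map. We may assume $G\neq1$. For $w\in W(K)$ we have
\[ |\varphi(T)-\varphi(w)|=\textstyle\prod_{\sigma\in G}|T-\sigma w|, \]
since the ratio of the two sides is the absolute value of a unit on $W$, hence constant, and it tends to $1$ at the boundary. For $\sigma\neq1$, the function $\sigma T-T$ has no zeros. Its absolute value is therefore a constant $d_\sigma$. Put
\[ d=\textstyle\min_{\sigma\neq1}d_\sigma,\qquad \rho=d\prod_{\sigma\neq1}d_\sigma. \]
The open discs of radius $d$ around the points $\sigma w$ are disjoint, and each maps isomorphically onto the open disc of radius $\rho$ around $\varphi(w)$. On the other hand, the closed disc of radius $d$ around $w$ contains two points of the fibre, and maps into the closed disc of radius $\rho$. Thus $\rho_Y(\varphi(w))=\rho$ for every $w$.
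\end{proof}

\begin{Proposition}\label{p:critical}
Let $D$ be a disc around $a\in C(K)$ and let $f$ be a non-constant unit on $D$ such that $df$ vanishes at $a$. Suppose that for all $n$, the cover $Y_n\to D$ obtained by adjoining $f^{1/p^n}$ is dominated at every point. Then $a\in\Sigma$.
\end{Proposition}
\begin{proof}
The hypotheses are preserved by shrinking $D$, so it suffices to find a resolved point in $D$. Identify $D$ with $\B$ and normalise $f(0)=1$. Then $|f-1|\leq|s|^2$, so the binomial series gives
\[ \rho_{Y_n}(0)\geq|p|^{(n+1)/2}. \]
Fix $c$ with $|c|<1$ and $f'(c)\neq0$. If $f=g^{p^n}$ on $\{|s-c|<r\}$, then $|g|=1$ on this disc, and so $|f'(c)|=|p^ng'(c)|\leq|p|^n/r$. This shows
\[ \rho_{Y_n}(c)\leq|p|^n/|f'(c)|. \]
For $n\gg0$ the two radii differ, so $Y_n$ has a point $y$ of positive genus by Lemma~\ref{l:radius}. Let $x\in D$ be its image. By hypothesis, $\cH(y)$ embeds into $\cH(x')$ for a point $x'$ above $x$ on a cover of $C$. Then $x'$ has positive genus, so $x$ is resolved.
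\end{proof}

\subsection{A pencil of Hodge--Tate differentials}

For a smooth rigid space $X$ over $K$ there is a functorial $\Z_p$-linear Hodge--Tate map
\[ \HT:H^1(X,\Z_p(1))\to H^0(X,\Omega^1_X), \]
which sends the Kummer class of a unit $f$ to $df/f$. If $X$ is a curve, the Hodge--Tate exact sequence shows that its image spans $H^0(X,\Omega^1_X)$ over $K$. See \cite[\S3.3]{Scholze}.

\begin{Proposition}\label{p:pencil}
There is a non-constant morphism $t:C\to\P^1$ with $t^{-1}(\P^1(\Q_p))\subseteq\Sigma$.
\end{Proposition}
\begin{proof}
We first show that every zero $a$ of a non-zero form $\omega=\HT(\lambda)$ on $C$ lies in $\Sigma$. On a disc around $a$, the class $\lambda\bmod p^n$ is the Kummer class of a unit $f_n$ with $f_n(a)=1$. We have $f_{n+1}=f_ng_n^{p^n}$ for units $g_n$ with $g_n(a)=1$, so $|g_n-1|\leq|s|$. On any smaller disc $D$, the $f_n$ therefore converge to a unit $f$, and
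\[ f/f_n=\big(\textstyle\prod_{m\geq n}g_m^{p^{m-n}}\big)^{p^n}. \]
Thus $\lambda|_D$ is the Kummer class of $f$, and $df/f=\omega|_D$. The covers $f^{1/p^n}$ of $D$ are restrictions of covers of $C$, hence dominated. So $a\in\Sigma$ by Proposition~\ref{p:critical}.

As $C$ has genus $\geq2$, the image of $\HT$ contains two $K$-linearly independent forms $\omega_1,\omega_2$. Put $t=\omega_1/\omega_2$. If $t(a)\in\P^1(\Q_p)$, then a non-trivial $\Z_p$-linear combination of $\omega_1$ and $\omega_2$ vanishes at $a$.
\end{proof}

In particular $\Sigma$ is infinite, and the results of \S\ref{s:ram} apply.

\begin{Proposition}\label{p:all}
We have $\Sigma=C(K)$.
\end{Proposition}
\begin{proof}
Let $t$ be as in Proposition~\ref{p:pencil}, and let $a\in C(K)$ be such that $\alpha=t(a)$ lies in $\overline\Q\setminus\Q$. Let $m=[\Q(\alpha):\Q]$. The $m+1$ numbers $1/(\alpha-i)$ for $0\leq i\leq m$ are linearly dependent over $\Q$. So there are integers $n_i$, not all zero, with $\sum_in_i/(\alpha-i)=0$. The rational function
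\[ f=\textstyle\prod_{i=0}^m(t-i)^{n_i} \]
is non-constant, it is a unit near $a$, and $df$ vanishes at $a$. Its zeros and poles lie in $t^{-1}(\P^1(\Q))\subseteq\Sigma$. By Proposition~\ref{p:patch}, the covers $f^{1/p^n}$ are dominated at all points of a disc around $a$ on which $f$ is a unit. Hence $a\in\Sigma$ by Proposition~\ref{p:critical}.

Since $\overline\Q\setminus\Q$ is dense in $\P^1(\C_p)$ and $t$ is open, such points $a$ are dense in $C(K)$. As $\Sigma$ is closed, the result follows.
\end{proof}

\section{Uniformisation}\label{s:main}

\subsection{Main Theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}]
1. If $x\in C(K)$, then $\cH(x)=K$ and there is nothing to prove. Otherwise $K(C)$ is dense in $\cH(x)$. By Krasner's lemma, every finite extension of $\cH(x)$ is then of the form $\cH(y)$, for a finite morphism of curves $Y\to C$ and a point $y$ above $x$. By Propositions~\ref{p:all} and~\ref{p:patch}, $Y$ is dominated at $x$. So the union of the fields $\cH(x')$ along a compatible system of points above $x$ is an algebraic closure of $\cH(x)$. This is the asserted injectivity. The completed residue fields of $\wt C$ are the completions of these unions.

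2. By part 1 and Lemma~\ref{l:local-global}, every cover of a domain in $C$ is virtually split. For a connected domain $U$, this says that the kernel of $\pi_1(U)\to\pi_1(C)$ acts trivially on every finite $\pi_1(U)$-set. Hence the kernel is trivial.

3. An \'etale morphism is locally an open immersion followed by a finite \'etale morphism \cite[Lemma~2.2.8]{Huber}. So $V$ is covered by finitely many affinoids, each of which is open in a cover of a domain in $C$. By the proof of part 2, one Galois cover $C'\to C$ splits all of these covers. Lemma~\ref{l:stallings} now applies to $V'=V\times_CC'\to C'$. It gives an open immersion $V'\hookrightarrow X'$ into a cover of $C'$.

Let $X\to C$ be the Weil restriction of $X'$ along $C'\to C$, which is again finite \'etale. By adjunction we obtain a morphism $V\to X$ over $C$ such that the composite
\[ V'\to X\times_CC'\to X' \]
is the given open immersion. So $V\to X$ is a monomorphism after base change to $C'$, and hence a monomorphism. It is also \'etale, so it is an open immersion.
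\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:embed}]
Let $h$ be a non-constant rational function on $C'$ and let $R$ be the set of its poles and critical points. Any domain in $C'\setminus R$ lies in a connected one, say $V$. A scalar multiple of $h$ is an \'etale map $V\to\B$. Identify $\B$ with a disc in $C$, apply Theorem~\ref{t:main}.3, and take the component containing $V$.
\end{proof}

\subsection{Universal covers of affinoids}

To deduce Theorem~\ref{t:unif}, it remains to compare different affinoids. We use a $p$-adic form of Abhyankar's trick of adding $p$-th powers; see \cite{Kedlaya,Achinger} for earlier versions.

\begin{Proposition}\label{p:commensurable}
Let $U$ be a connected affinoid open in a curve $X$. Then $U$ has a connected cover that is also a cover of $\B$. In particular, $\wt U\cong\wt\B$.
\end{Proposition}
\begin{proof}
We proceed in three steps, passing to a connected component whenever necessary.

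\emph{Step 1: We may assume that $\Omega^1_U$ is trivial.} We can suppose that $X$ has genus $g\geq1$. Let $J$ be its Jacobian. The quotient of $J(K)$ by any open subgroup is torsion. This follows from Raynaud uniformisation, because the value group of $K$ is $\Q$, its residue field is $\overline\F_p$, and $p^nx\to0$ for every point $x$ of a formal group.

Choose a disc disjoint from $U$, with centre $b$. The degree zero divisors supported in this disc define an open subgroup of $J(K)$, since $X^g\to J$ is generically \'etale. So a power of $\Omega^1_X(-(2g-2)b)$ is represented by such a divisor. Hence $\Omega^1_U$ is torsion, and it becomes trivial on a cyclic cover. From now on we only use that $U$ is a connected smooth affinoid of dimension one with a generator $\eta$ of $\Omega^1_U$.

\emph{Step 2: We may assume that $\Omega^1_U$ has an exact generator.} Let $u$ be a non-constant unit on $U$. The module $\Omega^1(U)/\O(U)du$ has finite length. As $K$ has characteristic zero, each of its elements is the class of an exact form. So we can write
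\[ \eta=d\psi+x\,du\qquad\text{with }\psi,x\in\O(U). \]
Choose successively $r\in K^\times$, $\epsilon\in K^\times$ and a power $N>1$ of $p$ such that, everywhere on $U$,
\[ |r\,du/\eta|<1,\qquad |\epsilon(\psi+ux)|\leq1,\quad|\epsilon ru|\leq1,\qquad |N|<|\epsilon ru|,\quad|N\,dx/\eta|<|\epsilon r|. \]
Define $V\to U$ by the following monic equation in a variable $z$:
\[ z^N=\epsilon(\psi+uy),\qquad\text{where }y:=x+rz. \]
Then $|z|\leq1$ on $V$, so $Nz^{N-1}-\epsilon ru$ is a unit and $V\to U$ is a cover. Differentiating the equation gives
\[ (Nz^{N-1}-\epsilon ru)\,dy=\epsilon r\,\eta+\epsilon r^2z\,du+Nz^{N-1}dx. \]
On the right, the first term strictly dominates the other two. Thus $dy$ generates $\Omega^1_V$.

\emph{Step 3: The map to $\B$.} Rescale $y$ so that $|y|<1$. By Noether normalisation there is a finite morphism $h:V\to\B$. Let $M$ be a power of $p$ with $|M\,dh/dy|<1$. Then $h^M+y:V\to\B$ is \'etale. It has the same reduction as the finite morphism $h^M$, so it is finite by \cite[\S6.3.5, Theorem~1]{BGR}.
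\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:unif}]
A finite disjoint union of Cantor sets is a Cantor set, so we may assume that $U$ is connected. The $\pi_1(C)$-torsor $\pi^{-1}(U)\to U$ is induced from the $\pi_1(U)$-torsor $\wt U\to U$. By Theorem~\ref{t:main}.2, $\pi_1(U)$ is a closed subgroup of $\pi_1(C)$. The projection onto the coset space $Q$ has a continuous section, as always for profinite groups. Together with Proposition~\ref{p:commensurable}, this gives
\[ \pi^{-1}(U)\cong\wt U\times\underline Q\cong\wt\B\times\underline Q. \]
By Proposition~\ref{p:all}, there is a resolved point outside $U$. So by Lemma~\ref{l:ell}, for each prime $\ell\neq p$ there is a connected cover of $C$ in which the preimage of $U$ has at least $\ell$ components. Hence $Q$ is infinite. Being compact and homogeneous, it has no isolated points. As it is also profinite and metrisable, it is a Cantor set.
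\end{proof}

\subsection{Morphisms modulo \texorpdfstring{$p^n$}{p\^{}n}}

\begin{proof}[Proof of Theorem~\ref{t:modpn}]
Choose a section $b\in\mathcal C'(\O_K)$ in the smooth locus, and a local equation $s$ for it. Then $s$ identifies the residue disc of $b$ with the open unit disc. The domain
\[ U=C'\setminus\{|s|<|p^n|\} \]
is connected and not proper, hence affinoid \cite{FM}. Let $\xi$ be its boundary point. By Proposition~\ref{p:commensurable}, there is a connected cover $\varphi:V\to U$ such that $V$ has an \'etale map to $\B$, and hence to $C$. By Theorem~\ref{t:main}.3, we can regard $V$ as a domain in a connected cover $X$ of $C$.

Let $W=\varphi^{-1}(C'\setminus\{|s|\leq|p^n|\})$. This is finite over a space without boundary, so it is open in the Berkovich space of $X$. Its closure is contained in $W\cup\varphi^{-1}(\xi)$. It is therefore a finite union of components of $X\setminus\varphi^{-1}(\xi)$, and $V_1=X\setminus W$ is a domain. We have
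\[ X=V\cup V_1,\qquad V\cap V_1=\varphi^{-1}(\{|s|=|p^n|\}). \]

By Raynaud's theory of formal models and semi-stable reduction, there is a semi-stable model $\mathcal X$ of $X$ such that $V$ and $V_1$ come from open formal subschemes $\mathcal V$ and $\mathcal V_1$, and $\varphi$ extends to $\mathcal V\to\mathcal C'$. On $\mathcal V\cap\mathcal V_1$, the function $\varphi^*s/p^n$ is power-bounded. It is thus regular, since the special fibre is reduced. So modulo $p^n$, the restriction of $\varphi$ to $\mathcal V\cap\mathcal V_1$ is the constant map $b$. Gluing $\varphi$ with the constant map on $\mathcal V_1$, we obtain
\[ \mathcal X\otimes\O_K/p^n\to\mathcal C'\otimes\O_K/p^n. \]
This is surjective because $U$ specialises onto the special fibre of $\mathcal C'$.

It remains to make the source stable. For each vertex $x$ of $\mathcal X$, the field $\cH(x)$ has a finite extension whose residue field has positive genus. By Theorem~\ref{t:main}.1 for $X$, there is thus a Galois cover $X_1\to X$ on which all points above vertices of $\mathcal X$ have positive genus. These points are vertices of the stable model $\mathcal X_1$. Hence $X_1\to X$ extends to a morphism $\mathcal X_1\to\mathcal X$ \cite[Theorem~5.13]{ABBR}, which is surjective by properness. We replace $X$ by $X_1$.
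\end{proof}

\subsection{The disc cannot be omitted}

Finally, we explain why Theorem~\ref{t:unif} does not extend to $U=C$, even for nearby curves.

\begin{Proposition}\label{p:sharp}
Up to isomorphism, only countably many curves $C'$ of genus $\geq2$ satisfy $\wt C'\cong\wt C$ over $K$.
\end{Proposition}
\begin{proof}
An isomorphism gives a surjection $f:\wt C\to C'$. Embed $C'$ in its Jacobian $J$. Only finitely many translations preserve $C'$, so there is an affinoid neighbourhood $B$ of $0$ in $J$ that contains no non-trivial one. Since $\wt C$ is quasi-compact, there is an open subgroup $H\subseteq\pi_1(C)$ such that
\[ \underline H\times\wt C\to J,\qquad(\gamma,x)\mapsto f(\gamma x)-f(x) \]
factors through $B$. We have $\O(\wt C)=K$ by \cite[Proposition~4.9]{HeuerLB}, so this map depends only on $\gamma$. Its values are then translations that preserve $C'$, so it vanishes. Hence $f$ descends to the cover $\wt C/H$ of $C$. There are countably many such covers, and each dominates only finitely many curves of genus $\geq2$ by the theorem of de Franchis--Severi.
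\end{proof}

\section{Open questions}

Theorem~\ref{t:main}.3 prescribes one part of a cover and gives no control over its other sheets. For this reason, our method does not decide the symmetric Ehrenpreis question \cite[Question~6.3]{Heuer}. Nor does it decide Litt's question whether two curves of genus $\geq 2$ over $\overline\F_p$ have a common finite \'etale cover, since our covers are in general not \'etale on special fibres.

We have also used that $K=\C_p$, both through Kummer theory and through the density of $\overline\Q$. Over $\C_p^\flat$, Theorem~\ref{t:main} fails for curves defined over $\overline\F_p$, because all their covers split over residue discs.

\begin{Question}
Does Theorem~\ref{t:main} hold for every curve of genus $\geq2$ over $\C_p^\flat$ that is not defined over $\overline\F_p$?
\end{Question}

\begin{thebibliography}{99}\small
\bibitem{Achinger} P.~Achinger, \emph{Wild ramification and $K(\pi,1)$ spaces}, Invent. Math. 210 (2017).
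\bibitem{ABBR} O.~Amini, M.~Baker, E.~Brugall\'e, J.~Rabinoff, \emph{Lifting harmonic morphisms I: metrized complexes and Berkovich skeleta}, Res. Math. Sci. 2 (2015).
\bibitem{BPR} M.~Baker, S.~Payne, J.~Rabinoff, \emph{On the structure of non-archimedean analytic curves}, Contemp. Math. 605 (2013).
\bibitem{Berkovich} V.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).
\bibitem{Arizona} C.~Blakestad, D.~Gvirtz-Chen, B.~Heuer, D.~Shchedrina, K.~Shimizu, P.~Wear, Z.~Yao, \emph{Perfectoid covers of abelian varieties}, arXiv:1804.04455.
\bibitem{BT} F.~Bogomolov, Y.~Tschinkel, \emph{Couniformization of curves over number fields}, in: Geometric methods in algebra and number theory, Progr. Math. 235 (2005).
\bibitem{BGR} S.~Bosch, U.~G\"untzer, R.~Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.
\bibitem{BL} S.~Bosch, W.~L\"utkebohmert, \emph{Stable reduction and uniformization of abelian varieties I}, Math. Ann. 270 (1985).
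\bibitem{BLR} S.~Bosch, W.~L\"utkebohmert, M.~Raynaud, \emph{N\'eron models}, Springer, 1990.
\bibitem{CC} G.~Chenevier, L.~Clozel, \emph{Corps de nombres peu ramifi\'es et formes automorphes autoduales}, J. Amer. Math. Soc. 22 (2009).
\bibitem{FM} J.~Fresnel, M.~Matignon, \emph{Sur les espaces analytiques quasi-compacts de dimension 1 sur un corps valu\'e complet ultram\'etrique}, Ann. Mat. Pura Appl. 145 (1986).
\bibitem{Heuer} B.~Heuer, \emph{Pro-\'etale uniformisation of abelian varieties}, arXiv:2105.12604.
\bibitem{HeuerLB} B.~Heuer, \emph{Line bundles on rigid spaces in the $v$-topology}, arXiv:2012.07918.
\bibitem{Huber} R.~Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.
\bibitem{Kedlaya} K.~Kedlaya, \emph{More \'etale covers of affine spaces in positive characteristic}, J. Algebraic Geom. 14 (2005).
\bibitem{Lepage1} E.~Lepage, \emph{Resolution of nonsingularities for Mumford curves}, Publ. RIMS 49 (2013), arXiv:1111.5342.
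\bibitem{Lepage2} E.~Lepage, \emph{Resolution of non-singularities and the absolute anabelian conjecture}, arXiv:2306.07058.
\bibitem{MT} S.~Mochizuki, S.~Tsujimura, \emph{Resolution of nonsingularities, point-theoreticity, and metric-admissibility for $p$-adic hyperbolic curves}, preprint, version of March 2024.
\bibitem{OpenAI} OpenAI, \emph{\'Etale covers with a prescribed exterior sheet}, preprint, September 2026, \texttt{github.com/openai/math}.
\bibitem{Scholze} P.~Scholze, \emph{Perfectoid spaces: a survey}, Current Developments in Mathematics 2012.
\bibitem{Scott} P.~Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978).
\bibitem{Stallings} J.~Stallings, \emph{Topology of finite graphs}, Invent. Math. 71 (1983).
\bibitem{Tamagawa} A.~Tamagawa, \emph{Resolution of nonsingularities of families of curves}, Publ. RIMS 40 (2004).
\end{thebibliography}
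\end{document}
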